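# Nonexistence of smooth 3D transonic flows past a generic body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 3D steady potential equation of a polytropic gas outside a solid body. For a generic body, we show that no smooth flow with a subsonic free stream contains a supersonic point. Genericity holds in the sense of Baire category and of Gaussian measure, among smooth or real analytic bodies, and it persists when finitely many shape parameters may be adjusted. The obstruction is local: a generic smooth wall carries no smooth bounded supersonic region, whatever the surrounding flow. We assume no smallness, no symmetry and no nondegeneracy of the sonic set. This gives a three-dimensional, nonperturbative counterpart of Morawetz's theorem on plane profiles. The main ingredient is a nonlocal multiplier, built from the Hilbert transform along streamlines, whose positivity does not depend on the type of the equation.

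**Keywords:** Transonic flow, potential equation, supersonic pocket, mixed type, wave action

**Mathematical Subject Classification:** 35M12, 35Q31, 76H05

## 1 Introduction

Consider a 3D steady, isentropic and irrotational flow of a polytropic gas with exponent $\gamma>1$. Let $u=\nabla\Phi$ be the velocity and $q=|u|$. In suitable units, Bernoulli's law gives the density $\rho$ and the sonic speed $c$ by $c^2=\rho^{\gamma-1}=1-\frac{\gamma-1}{2}q^2$. The Euler equations reduce to
$$
\operatorname{div}(\rho\nabla\Phi)=0. \tag{1.1}
$$
Throughout, $\Phi$ is single valued and $\rho>0$. The Mach number $M=q/c$ increases with $q$ and equals $1$ at $q=c_*:=\sqrt{2/(\gamma+1)}$. Equation (1.1) is elliptic for $M<1$ and hyperbolic for $M>1$.

On a solid wall, with unit normal $\nu$ pointing into the gas, one imposes
$$
\partial_\nu\Phi=0. \tag{1.2}
$$
A flow past a body with subsonic free stream also satisfies
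$$
u\to u_\infty\ \text{ as } |x|\to\infty,\qquad |u_\infty|<c_*,\qquad u-u_\infty\in L^2. \tag{1.3}
$$
The last condition is no restriction, by the asymptotic estimates of [10].

Smooth subsonic solutions of (1.1)–(1.3) exist up to a critical value of $|u_\infty|$, at which the maximal Mach number reaches $1$ (see [9, 10]). Beyond that value one observes a bounded supersonic region, usually closed by a shock. The question whether the shock is necessary is known as the transonic controversy (see [3, 6]). We show that in three dimensions smoothness must be lost for almost every body.

Let $\Sigma$ be the smooth boundary of a compact body with connected exterior. Let $(\sigma,z)\in\Sigma\times(-z_0,z_0)$ be normal coordinates near $\Sigma$, with $z$ increasing outwards. For $h\in C^\infty(\Sigma)$ with $|h|<z_0$, let $\Sigma_h$ be the surface $\{z=h(\sigma)\}$ and $\Omega_h$ its exterior. Set
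$$
\mathscr T=\{h:\ \text{for some } u_\infty,\ \text{(1.1)–(1.3) has a solution in } C^{12}(\overline{\Omega_h}) \text{ with } \max M>1\}.
$$

We call $\mathscr S\subset C^\infty(\Sigma)$ *negligible* if the following holds for every separable Fréchet space $E$ which is continuously and densely embedded in $C^\infty(\Sigma)$: the set $\mathscr S\cap E$ is meagre in $E$, and it is null for every Gaussian measure on $E$ with full support. For example, $E$ may be $C^\infty(\Sigma)$ or, when $\Sigma$ is analytic, a Banach space of real analytic functions.

**Theorem 1.1.** *The set $\mathscr T$ is negligible. So is $\mathscr T+L$, for every finite dimensional subspace $L\subset C^\infty(\Sigma)$.*

Thus, for almost every body, every smooth flow past it has $M\le1$ everywhere, for all subsonic free streams at once. Adjusting finitely many prescribed shape parameters does not change this.

For smooth walls, no condition at infinity is needed. A *pocket* on $\Sigma_h$ is a $C^{12}$ solution of (1.1)–(1.2) on a relatively open set $\mathcal O\subset\overline{\Omega_h}$, such that $\{M\ge1\}$ is a compact subset of $\mathcal O$ and $M>1$ somewhere.

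**Theorem 1.2.** *The set of $h$ for which $\Sigma_h$ carries a pocket is meagre in $C^\infty(\Sigma)$.*

**Remark 1.1.** The closest earlier results are those of Morawetz [15], extended to nonsymmetric profiles by Cook [7]. They start from a plane transonic flow with a prescribed structure of the sonic line, and show that suitable changes of the profile in the supersonic region destroy it. The proofs rest on hodograph-type transformations, which are special to two dimensions. We know of no earlier theorem of this kind for general 3D bodies. Theorems 1.1 and 1.2 exclude all smooth transonic flows, whether or not they are close to a given one.

**Remark 1.2.** For equation (1.1), Ding, Xin and Yin [8] prove that every nontrivial short pulse on a supersonic inflow plane produces a shock. For unsteady irrotational flow, Klainerman, Wang, Yang and Yu [11] prove shock formation for all small compactly supported disturbances. Both results concern hyperbolic Cauchy problems near a constant state. Here the supersonic region is unknown, it has no inflow plane, and the equation degenerates on its boundary.

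**Remark 1.3.** Our theorems are nonexistence statements in the class $C^{12}$. We do not construct the flow with a shock. Nor do we exclude continuous flows of lower regularity, and in this respect the plane results of [15] are stronger.

**Remark 1.4.** Theorem 1.2 allows an arbitrary flow away from the pocket. It therefore applies to pockets on a lifting wing away from the wake, and to subsonic–supersonic–subsonic flows in ducts. It does not apply to flows which leave a nozzle at supersonic speed, where smooth transonic solutions are known to exist [13, 17].

**Remark 1.5.** Exceptional walls do occur. For shock-free plane profiles, see [2]. Also, every analytic wall carries a pocket. Indeed, near a strictly convex point $x_0$, prescribe (1.2) and an analytic potential on the wall with speed $(c_*+\varepsilon)(1-|x-x_0|^2)$. The Cauchy–Kovalevskaya theorem gives a solution in a neighbourhood independent of small $\varepsilon>0$. By convexity $\partial_\nu q<0$, so this solution is a pocket. Hence the meagre set in Theorem 1.2 is dense, and the conditions at infinity are needed in the analytic case of Theorem 1.1.

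We next describe the proof. Busemann, Frankl and Guderley argued that a wave emitted by a small bump is reflected inside the pocket and concentrates at its end (see [3]). In three dimensions the rays can be complicated, and we do not follow them.

**• A multiplier which does not see the type**

Take $s=\Phi$ as a coordinate, and let $y$ label the streamlines. The linearization of (1.1) becomes
$$
\partial_s(k\,\partial_s\psi)+\operatorname{div}_y(B\nabla_y\psi)=0,
$$
where $B>0$ and $k$ has the sign of $1-M^2$. We multiply by a localized version of $|D_s|^{-1}(f(s)\partial_s\psi)$. The coefficient $k$ then enters only through a commutator with the Hilbert transform, which is smoothing. The remaining term has a sign when $f'\ge0$. This is a positive commutator argument, and it expresses the conservation of wave action in the sense of [5].

**• Waves emitted by the wall**

By this estimate, a smooth solution carries no waves upstream or downstream of a bump, modulo compact terms. A short wave on the wall, however, emits a Mach wave of comparable size. Hence, within a suitable infinite dimensional family of bumps, those which admit a nearby flow past the body depend on finitely many parameters. For Theorem 1.2 we replace this dimension count by a comparison of metric entropies, in the manner of [12, 14].

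The paper is organized as follows. Section 2 shows that a pocket meets the wall, and introduces the norms. Section 3 proves the wave action estimate. Section 4 treats the emitted wave, and Section 5 compares two nonlinear flows. Theorems 1.1 and 1.2 are proved in Sections 6 and 7.

**Notations.** We write $e=u/q$, $q_e=e\cdot\nabla q$ and $\nabla^\perp q=\nabla q-q_e e$. The functions $\psi$, $v$ and $\vartheta$ below are real. For a function on the gas region, $H^{-1}$ and $H^{-2}$ denote the norms on $\mathbb R^3$ of its extension by zero. Functions on $\Sigma$ are regarded as functions independent of $z$. The relation $a\lesssim b$ means $a\le Cb$, with $C$ independent of the functions being estimated.

## 2 Some preliminaries

### 2.1 Basic properties of a pocket

Where $q>0$, irrotationality gives $(e\cdot\nabla)e=\nabla^\perp q/q$, and (1.1) gives $\operatorname{div}e=(M^2-1)q_e/q$. Set
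$$
W=(e\cdot\nabla)e-(\operatorname{div}e)\,e=q^{-1}\big(\nabla^\perp q-(M^2-1)q_e\,e\big). \tag{2.1}
$$
Then $\operatorname{div}W=\partial_ie^j\,\partial_je^i-(\operatorname{div}e)^2$. In terms of the second fundamental form $\mathrm{II}$ of the level surfaces of $\Phi$, this reads
$$
\operatorname{div}W=|\mathrm{II}|^2-(M^2-1)^2q_e^2/q^2. \tag{2.2}
$$

The plane case of the next lemma goes back to Nikolskii and Taganov [16].

**Lemma 2.1.** *Every pocket has a point on the wall at which $M>1$.*

*Proof.* Suppose that $M\le1$ on the wall. Let $F_\varepsilon(q)=\min\{1,(q-c_*)_+/\varepsilon\}$. This function has compact support and vanishes on the wall. With $\omega=\exp(-\lambda\Phi)$, we get
$$
\int \omega F_\varepsilon\operatorname{div}W=-\int\omega F_\varepsilon'\,W\cdot\nabla q+\lambda\int\omega F_\varepsilon\,W\cdot u. \tag{2.3}
$$
By (2.1), $W\cdot\nabla q\ge-C(q-c_*)$ where $q\ge c_*$. The first term on the right is therefore at most $C_\lambda|\{c_*<q<c_*+\varepsilon\}|$, which tends to zero with $\varepsilon$.

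Define $G$ by $G(c_*)=0$ and $G'(q)=(M^2-1)_+/(\rho q)$. Where $q>c_*$, one has $W\cdot u=-\rho u\cdot\nabla G(q)$. By (1.1), the last term of (2.3) converges to
$$
-\lambda\int\omega\,\rho u\cdot\nabla G=-\lambda^2\int\omega\rho q^2G.
$$
Using (2.2) on the left of (2.3), we obtain
$$
\lambda^2\int\omega\rho q^2G\le C\int\omega\,(q-c_*)_+^2,
$$
with $C$ independent of $\lambda$. Since $\rho q^2G\gtrsim(q-c_*)_+^2$, a large $\lambda$ forces $q\le c_*$ everywhere. This contradicts the definition of a pocket. ∎

Call a pocket *regular* if no connected component of a level set of $\Phi$ consists entirely of sonic points. Let $\mathscr Z$ be the set of $h$ for which some plane meets $\Sigma_h$ orthogonally along an arc.

**Lemma 2.2.** *If $h\notin\mathscr Z$, then every pocket on $\Sigma_h$ is regular.*

*Proof.* Let $S$ be a component consisting of sonic points. It is a compact surface whose boundary, if any, lies on the wall. The field $\nabla^\perp q/q$ is tangent to the level surfaces and vanishes on $S$, so its divergence vanishes on $S$. By (2.1) and (2.2),
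$$
|\mathrm{II}|^2=-\frac{dM^2}{dq}\,\frac{q_e^2}{q}\le0\quad\text{on } S.
$$
Thus $S$ lies in a plane, and so has nonempty boundary. Its normal $e$ is tangent to the wall. Hence $h\in\mathscr Z$. ∎

### 2.2 Nearby flows

After shrinking the domain of a pocket, we may assume that $\mathcal O=O\cap\overline{\Omega_h}$, where $O$ is a finite union of rational balls, and that $\Phi$ is the restriction of a function in $C^{12}(\mathbb R^3)$. For fixed $O$ we call such a pair $(h,\Phi)$ a *configuration*. We use the topology of $C^\infty(\Sigma)\times C^{12}_{\rm loc}(\mathbb R^3)$.

A solution of (1.1)–(1.3) with $\max M>1$, extended to $\mathbb R^3$, gives an *exterior configuration*. In this case $O=\mathbb R^3$, and convergence also requires that $u_\infty$ converge and that $\nabla\Phi-u_\infty$ converge in $C_0\cap L^2$. Each of these countably many spaces of configurations is separable and metrizable.

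In the rest of this section and in Sections 3–5, we fix a regular configuration $(h_0,\Phi_0)$. We also fix a compact set $K\subset O$ on which $\nabla\Phi_0\ne0$ and whose interior contains $\{M\ge1\}$.

The constructions in Sections 2.3–4 use only bounds in $C^{12}$, finitely many coordinate boxes with prescribed overlaps, and finitely many strict inequalities. All of these persist under small perturbations. The resulting constants are therefore uniform for $(h,\Phi)$ near $(h_0,\Phi_0)$.

### 2.3 Streamline coordinates and anisotropic norms

Let $A=\rho(I-c^{-2}u\otimes u)$, and define
$$
P\psi=\operatorname{div}(A\nabla\psi),\qquad N\psi=A\nabla\psi\cdot\nu=\rho\,\partial_\nu\psi.
$$
For $\psi$ supported in $K$,
$$
\mathfrak a(\psi,v):=\int_{\Omega_h}A\nabla\psi\cdot\nabla v=-\int_{\Omega_h}v\,P\psi-\int_{\Sigma_h}v\,N\psi. \tag{2.4}
$$

The field $Y=u/q^2$ is tangent to the wall, and $Y\Phi=1$. We can therefore cover $K\cap\overline{\Omega_h}$ by finitely many *boxes* with coordinates $(s,y)\in I_i\times D_i$, where $s=\Phi$ and $\partial_s=Y$. Each $D_i$ is a disc, or a half disc in which the wall is $\{y^2=0\}$. Since $\nabla\Phi\cdot\nabla y^a=0$,
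$$
A\nabla\psi\cdot\nabla v\,dx=(k\,\psi_sv_s+B\nabla_y\psi\cdot\nabla_yv)\,ds\,dy. \tag{2.5}
$$
Here $k,B\in C^{10}$, the matrix $B$ is symmetric and positive definite, and $k$ is a positive multiple of $1-M^2$.

Choose cutoffs $\chi_i$ supported in the boxes, with $\sum\chi_i^2=1$ near $K\cap\overline{\Omega_h}$. For $|r|\le3$ define
$$
|v|_r^2=\sum_i\|\chi_iv\|_{L^2_yH^r_s}^2,\qquad [v]_r^2=\sum_i\|\chi_i\nabla_yv\|^2_{L^2_yH^r_s},\qquad \|v\|_r=|v|_r+[v]_r.
$$
Transition maps have locally the form $(s,y)\mapsto(s,y'(y))$. Hence $|v|_r$ and $[v]_r$ control the local $L^2_yH^r_s$ norms of $v$ and of $\nabla_yv$ near $K$, in any box. By the trace theorem in $y$ for $H^r_s$-valued functions, $\|v\|_r$ also controls the local $L^2_{y^1}H^r_s$ norms of $v$ on the wall. In particular, for $F$ and $g$ supported in $K$,
$$
\Big|\int_{\Omega_h}Fv\Big|+\Big|\int_{\Sigma_h}gv\Big|\lesssim(\|F\|_{C^1}+\|g\|_{C^1})\,\|v\|_{-1/2}. \tag{2.6}
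$$

On functions with fixed compact support, $H^1_yH^{-1/2}_s$ embeds compactly in $L^2_yH^{-1}_s$, which embeds continuously in $H^{-1}$. By Ehrling's lemma, for $\psi$ supported in $K$ and any $\eta>0$,
$$
\|\psi\|_{H^{-1}}\lesssim|\psi|_{-1},\qquad |\psi|_{-1}\le\eta\|\psi\|_{-1/2}+C_\eta\|\psi\|_{H^{-2}}. \tag{2.7}
$$

## 3 The wave action estimate and lower order estimates

In this section $\psi\in C^3(\overline{\Omega_h})$ is supported in $K$. A function of one variable is identified with its composition with $\Phi$.

**Lemma 3.1.** *Let $f,\phi\in C^\infty(\mathbb R)$ be real with $f'=\phi^2$, and let $\varepsilon>0$ be small. There is a function $v$, supported where $\operatorname{dist}(\Phi,\operatorname{supp}f)\le\varepsilon$, such that*
$$
\|v\|_{-1/2}\lesssim\|\psi\|_{-1/2},\qquad [\phi\psi]_{-1/2}^2\lesssim|\mathfrak a(\psi,v)|+\|\psi\|_{-1}^2. \tag{3.1}
$$

*Proof.* Take an even $\kappa_0\in C_0^\infty(-\varepsilon,\varepsilon)$ equal to $1$ near $0$. Let $\Lambda$ be convolution with $\ell(\tau)=-\pi^{-1}\kappa_0(\tau)\log|\tau|$, and put $\mathcal H=\partial_s\Lambda$. We first record two facts in one variable.

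The kernel of $\mathcal H$ is $\mathrm{p.v.}\,\kappa_1(\tau)/\tau$, where $\kappa_1$ is smooth, even and compactly supported. Let $\alpha\in C_0^{10}$ be a scalar or a symmetric matrix. Exchanging $s$ and $s'$ gives
$$
\int\alpha Z\cdot\mathcal H(fZ)\,ds=\frac12\iint Z(s)\cdot\kappa_1(s-s')\,\frac{\alpha(s)f(s')-\alpha(s')f(s)}{s-s'}\,Z(s')\,ds\,ds'.
$$
The kernel on the right is compactly supported and of class $C^9$. Therefore, whatever the sign of $\alpha$,
$$
\Big|\int\alpha Z\cdot\mathcal H(fZ)\,ds\Big|\lesssim\|Z\|_{H^{-2}}^2. \tag{3.2}
$$

Next, $\hat\ell(\xi)=\langle\xi\rangle^{-1}+O(\langle\xi\rangle^{-2})$. Thus $\Lambda-\langle D_s\rangle^{-1}$ maps $H^{-1}$ to $H^1$, and so does the commutator of $\Lambda$ with a function in $C_0^{10}$. For a symmetric matrix $b\in C^{10}_0$ and $Z$ supported in a fixed interval, it follows that
$$
\int b^2Z\cdot\Lambda(\phi^2Z)\,ds=\|b\phi Z\|_{H^{-1/2}}^2+O(\|Z\|_{H^{-1}}^2). \tag{3.3}
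$$

Now define
$$
v(x)=\int\ell(\tau)\,(f\,Y\psi)\big(\exp(-\tau Y)x\big)\,d\tau.
$$
This makes sense for small $\varepsilon$, because $Y$ is tangent to the wall. The function $v$ has the stated support. Near each $\operatorname{supp}\chi_i$ it equals $\Lambda(f\psi_s)$, and we may cut $\psi$ off inside the box without changing $v$ there. The operator $\Lambda f\partial_s$ has order zero and commutes with $\nabla_y$. This proves the first inequality of (3.1).

With $Z=\nabla_y\psi$, we have
$$
v_s=\mathcal H(f\psi_s),\qquad \nabla_yv=\mathcal H(fZ)-\Lambda(\phi^2Z).
$$
Inserting $\sum\chi_i^2=1$ into (2.5) gives
$$
\mathfrak a(\psi,v)=\sum_i\iint\chi_i^2\Big\{k\psi_s\,\mathcal H(f\psi_s)+BZ\cdot\mathcal H(fZ)-BZ\cdot\Lambda(\phi^2Z)\Big\}\,ds\,dy.
$$
By (3.2), the first two terms contribute $O(\|\psi\|_{-1}^2)$. Apply (3.3) to the third term with $b=\chi_iB^{1/2}$. Since multiplication by $B^{-1/2}$ is locally bounded on $H^{-1/2}_s$, the second inequality of (3.1) follows. ∎

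Lemma 3.1 controls only derivatives across the streamlines. The next lemma controls $\psi$ itself and shows that the error term is compact. Let $\mathfrak m(\psi)$ be the least constant such that $|\mathfrak a(\psi,v)|\le\mathfrak m(\psi)\|v\|_2$ for all $v\in C^3$.

**Lemma 3.2.** *It holds that*
$$
\|\psi\|_{-2}\lesssim|\psi|_{-1}+\mathfrak m(\psi), \tag{3.4}
$$
$$
|\psi|_{-1/2}\lesssim[\psi]_{-1/2}+|\psi|_{-1}+\mathfrak m(\psi). \tag{3.5}
$$

*Proof.* In the $i$-th box, extend $B$ from a neighbourhood of $\operatorname{supp}\chi_i$ to all $s\in\mathbb R$, keeping it uniformly positive. Let $S=(\lambda^2-\partial_s^2)^{-1}$. The operator $SBS^{-1}-B=S[\partial_s^2,B]$ has norm $O(\lambda^{-1})$ on $L^2$. For a fixed large $\lambda$ we therefore have
$$
\int BZ\cdot S^2Z\,ds\gtrsim\|Z\|^2_{H^{-2}}.
$$

Put $\psi_i=\chi_i\psi$ and $v_i=\chi_iS^2\psi_i$, so that $\|v_i\|_2\lesssim\|\psi\|_{-2}$. In $\mathfrak a(\psi,v_i)$, the term containing $k$ is $O(|\psi|_{-1}^2)$. The term containing $B$ equals
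$$
\iint B\nabla_y\psi_i\cdot S^2\nabla_y\psi_i\,ds\,dy+O(|\psi|_{-2}\|\psi\|_{-2}).
$$
Summing over $i$ gives
$$
\|\psi\|_{-2}^2\lesssim|\psi|_{-1}^2+\big(|\psi|_{-2}+\mathfrak m(\psi)\big)\|\psi\|_{-2},
$$
which proves (3.4).

Call a point *good* if the $L^2_yH^{-1/2}_s$ norm of $\psi$, localized near that point, is bounded by a constant times the right side of (3.5) for all $\psi$. Points outside $K$ are good. If $(s_0,y_0)$ is good, then every point $(s_0,y)$ of the same box is good. This follows from the Poincaré inequality in $y$ for $H^{-1/2}_s$-valued functions.

Every nonsonic point is good. To see this, take a small box around it in which $k\ne0$, and a cutoff $\eta(y)\ge0$ with integral one. Set $\bar\psi=\int\psi\eta\,dy$ and $\bar k=\int k\eta\,dy\ne0$. Testing with functions $\eta(y)v_0(s)$ bounds
$$
\partial_s\int k\psi_s\eta\,dy
$$
in $H^{-2}_{\rm loc}$ by $C([\psi]_{-1/2}+\mathfrak m(\psi))$. By the Poincaré inequality, $\psi-\bar\psi$ is locally bounded in $L^2_yH^{-1/2}_s$ by $C[\psi]_{-1/2}$. Hence $(\bar k\bar\psi_s)_s$ is controlled in $H^{-5/2}_{\rm loc}$. The elliptic estimate in one variable then bounds $\bar\psi$ in $H^{-1/2}_{\rm loc}$, with the additional term $C|\psi|_{-1}$.

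The points which are not good thus form a set of sonic points which is open and closed in each level set of $\Phi$. By regularity this set is empty. A finite covering of $K$ gives (3.5). ∎

## 4 Waves emitted by the wall

The slip condition can be written as $\rho u\cdot\nabla(z-h)=0$ on $\{z=h\}$. Its linearization, for variations $\psi$ of $\Phi$ and $g$ of $h$, is
$$
N\psi=Tg,\qquad Tg:=\beta\,u\cdot\nabla g+\beta_0\,g. \tag{4.1}
$$
Here $\beta=\rho/|\nabla(z-h)|>0$ and $\beta_0\in C^{10}$.

By Lemma 2.1, there is a point $x_0\in\Sigma_{h_0}$ with $M>1$. Choose $t\in C^\infty(\Sigma)$ which vanishes at $x_0$ and whose gradient along $\Sigma_{h_0}$ at $x_0$ is $e(x_0)$. For a cutoff $\chi\in C^\infty(\Sigma)$ and an open interval $I\ni0$, define
$$
J\vartheta=\chi\,\vartheta'(t),\qquad \vartheta\in C_0^\infty(I). \tag{4.2}
$$

**Proposition 4.1.** *One can choose $I$, and $\chi$ supported in the supersonic part of the wall, so that the following holds uniformly near $(h_0,\Phi_0)$. For all $\vartheta\in C_0^\infty(I)$ and all $\psi\in C^3(\overline{\Omega_h})$ supported in $K$,*
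$$
\|\psi\|_{H^{-1}}+\|\vartheta\|_{H^{3/2}}\lesssim\mathcal R+\|\psi\|_{H^{-2}}, \tag{4.3}
$$
*where*
$$
\mathcal R=\|P\psi\|_{C^1}+\|N\psi-TJ\vartheta\|_{C^1}+\|\vartheta\|_{H^1}.
$$

*Proof.* We may assume that $\Phi_0(x_0)=0$.

**Step 1. Construction of the emitted wave.** We use the classical progressing wave ansatz. Solve the eikonal equation
$$
A\nabla\varphi\cdot\nabla\varphi=0,\qquad \varphi=t\ \text{ on the wall}.
$$
At $x_0$ it reads $(\partial_\nu\varphi)^2=M^2-1>0$. The problem is therefore noncharacteristic, and we take the negative root.

The *rays* are the integral curves of $X=-A\nabla\varphi$. At $x_0$,
$$
X\cdot\nu=\rho\sqrt{M^2-1}>0,\qquad X\Phi=\rho q(M^2-1)>0,\qquad \partial_s\varphi>0,\qquad \partial_{y^2}\varphi\ne0.
$$
We work in a small supersonic box around $x_0$ in which these four quantities keep their signs. Choose $\varepsilon$ small, and then $\chi$ with $\chi(x_0)=1$ and small support. We arrange that $|\Phi|<\varepsilon$ on the part of the wall in $\operatorname{supp}\chi$, and that the rays issuing from it stay in the box until $\Phi=10\varepsilon$.

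Let $a_0$ solve the transport equation
$$
2A\nabla\varphi\cdot\nabla a_0+a_0P\varphi=0,\qquad a_0\,N\varphi=\chi\beta\,u\cdot\nabla t\ \text{ on the wall}.
$$
Let $a_1$ be supported in the box and satisfy $a_1N\varphi=T\chi-Na_0$ on the wall. The functions $\varphi$, $a_0$ and $a_1$ are at least of class $C^8$. Take a smooth $\kappa$ with $\kappa=1$ for $s\le8\varepsilon$ and $\kappa=0$ for $s\ge9\varepsilon$. Set
$$
w=\kappa(s)\big(a_0\vartheta'(\varphi)+a_1\vartheta(\varphi)\big).
$$
Then $w$ is supported in the box. In $\{s\le8\varepsilon\}$, the eikonal and transport equations give
$$
Pw=b_1\vartheta'(\varphi)+b_2\vartheta(\varphi),\qquad Nw-TJ\vartheta=b_3\vartheta(t), \tag{4.4}
$$
with $b_j\in C^6$ independent of $\vartheta$.

**Step 2. Estimates for the wave.** For fixed $y$, the map $s\mapsto\varphi(s,y)$ is a diffeomorphism. Therefore
$$
\|w\|_{-1/2}\lesssim\|\vartheta\|_{H^{3/2}},\qquad \|w\|_{-1}\lesssim\|\vartheta\|_{H^1}. \tag{4.5}
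$$
In (4.4), write $\vartheta'(\varphi)=\partial_{y^2}(\vartheta(\varphi))/\partial_{y^2}\varphi$. Integrating by parts in $y^2$ and using the trace bound of Section 2.3, we get
$$
\Big|\int_{\Omega_h}v\,Pw\Big|+\Big|\int_{\Sigma_h}v\,(Nw-TJ\vartheta)\Big|\lesssim\|\vartheta\|_{H^{1/2}}\|v\|_{-1/2} \tag{4.6}
$$
for every $v$ supported in $\{s\le7\varepsilon\}$.

Choose smooth functions $\phi_\pm$ such that

- $\phi_+=0$ for $s\le2\varepsilon$ and $\phi_+=1$ for $s\ge3\varepsilon$;
- $\phi_-=1$ for $s\le5\varepsilon$ and $\phi_-=0$ for $s\ge6\varepsilon$.

Let $x_1$ be the point with $s=4\varepsilon$ on the ray from $x_0$. Then $\varphi(x_1)=0$ and $a_0(x_1)\neq0$. Near $x_1$ we have $\phi_+\phi_-=1$. There $\partial_{y^2}w$ is a nonvanishing multiple of $\vartheta''(\varphi)$, plus multiples of $\vartheta'(\varphi)$ and $\vartheta(\varphi)$.

Take $I$ so short that, for all $y$ near $y(x_1)$, the function $\varphi(\cdot,y)$ covers a neighbourhood of $\bar I$ inside this neighbourhood of $x_1$. Integrating over these $y$ gives
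$$
\|\vartheta\|_{H^{3/2}}\lesssim[\phi_+\phi_-w]_{-1/2}+\|\vartheta\|_{H^{1/2}}. \tag{4.7}
$$

**Step 3. The upstream and downstream estimates.** Put $\mathcal X=\|\psi\|_{-1/2}+\|\vartheta\|_{H^{3/2}}$. The function $TJ\vartheta$ vanishes for $s\ge\varepsilon$. By (2.4), (2.6) and (4.6),
$$
\begin{aligned}
|\mathfrak a(\psi,v)|&\lesssim\mathcal R\,\|v\|_{-1/2}&&\text{if }\operatorname{supp}v\subset\{s\ge\varepsilon\},\\
|\mathfrak a(\psi-w,v)|&\lesssim\mathcal R\,\|v\|_{-1/2}&&\text{if }\operatorname{supp}v\subset\{s\le7\varepsilon\}.
\end{aligned}
$$
Apply Lemma 3.1 to $\psi$ with $f=\int_{-\infty}^s\phi_+^2$, and to $\psi-w$ with $f=-\int_s^\infty\phi_-^2$. Using (4.5), we obtain
$$
[\phi_+\psi]_{-1/2}^2+[\phi_-(\psi-w)]_{-1/2}^2\lesssim\mathcal R\mathcal X+\mathcal R^2+\|\psi\|_{-1}^2. \tag{4.8}
$$

We have the two identities
$$
\phi_+\phi_-w=\phi_-(\phi_+\psi)-\phi_+\big(\phi_-(\psi-w)\big),
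$$
$$
\psi=\phi_+\psi+(1-\phi_+)\phi_-(\psi-w)+(1-\phi_+)w.
$$
By the first identity and (4.7), the right side of (4.8) controls $\|\vartheta\|^2_{H^{3/2}}$. By the second identity and (4.5), it then controls $[\psi]_{-1/2}^2$.

On the wall, $TJ\vartheta$ is bounded in $L^2_{y^1}H^{-1}_s$ by $C\|\vartheta\|_{H^1}$. Hence $\mathfrak m(\psi)\lesssim\mathcal R$. From (3.5) we conclude that
$$
\mathcal X\lesssim\mathcal R+\|\psi\|_{-1}.
$$
Interpolation in $s$ and (3.4) give, for any $\eta>0$,
$$
\|\psi\|_{-1}\le\eta\,\mathcal X+C_\eta\big(|\psi|_{-1}+\mathcal R\big).
$$
Taking $\eta$ small, we get $\mathcal X\lesssim\mathcal R+|\psi|_{-1}$. The two inequalities in (2.7) now prove (4.3). ∎

## 5 Estimates for the difference of two flows

We transfer nearby flows to $\Omega:=\Omega_{h_0}$. Set
$$
\Psi_h(\sigma,z)=\big(\sigma,\ z+\zeta\,(h-h_0)(\sigma)\big),\qquad U=\Phi\circ\Psi_h,
$$
and extend $\Psi_h$ by the identity. Here $\zeta=\zeta(z-h_0(\sigma))$ is a cutoff equal to $1$ near the wall. We take its support so thin that $\overline\Omega\cap\operatorname{supp}(\zeta\chi)$ is supersonic for $\Phi_0$.

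Choose $\zeta_1\in C_0^\infty(\operatorname{int}K)$ equal to $1$ near the set $\{M\ge1\}$ of $\Phi_0$, and $\zeta_2\in C_0^\infty(O)$ equal to $1$ near $K$. Then $\Phi_0$ is strictly subsonic on the compact set
$$
\mathcal C=\overline\Omega\cap\operatorname{supp}\zeta_2\cap\operatorname{supp}(1-\zeta_1).
$$
For two configurations $(h_1,\Phi_1)$, $(h_2,\Phi_2)$ and any $\vartheta\in C_0^\infty(I)$, write
$$
\delta h=h_2-h_1,\qquad \delta U=U_2-U_1,\qquad g=\delta h-J\vartheta.
$$

**Proposition 5.1.** *There are a neighbourhood $\mathcal N$ of $(h_0,\Phi_0)$ and continuous linear maps $\Pi$ on $H^{-1}(\mathbb R^3)$ and $\Pi'$ on $H^{3/2}(\mathbb R)$, both of finite rank, with the following property. For any two configurations in $\mathcal N$ and any $\vartheta\in C_0^\infty(I)$,*
$$
\|\vartheta\|_{H^{3/2}}\lesssim|\Pi(\zeta_1\delta U)|+|\Pi'\vartheta|+\|g\|_{C^3}+\|\delta U\|_{C^2(\mathcal C)}. \tag{5.1}
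$$
*For exterior configurations, the last term can be replaced by $|\delta u_\infty|$, where $\delta u_\infty$ is the difference of the free stream velocities.*

*Proof.* **Step 1. Linearization.** Define $\psi$ on the first flow region by
$$
\psi\circ\Psi_{h_1}=\delta U-\zeta\,\delta h\,(\partial_z\Phi_1)\circ\Psi_{h_1}.
$$
This is Alinhac's good unknown [1].

After composition with $\Psi_h$, equation (1.1) and the slip condition are smooth relations between the derivatives of $(h,U)$ of order at most two. Expand them at $(h_1,U_1)$. Since $\Phi_1$ is a solution, the chain rule shows that the linear terms are $P\psi$ and a positive multiple of $N\psi-T\delta h$. Here the operators are those of the first flow. Hence, on $\Psi_{h_1}(\operatorname{supp}\zeta_1)$,
$$
\|P\psi\|_{C^1}+\|N\psi-T\delta h\|_{C^1}\lesssim\|\zeta_2\delta U\|_{C^3}^2+\|\delta h\|_{C^3}^2.
$$
The Sobolev and interpolation inequalities give
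$$
\|\zeta_2\delta U\|_{C^3}^2\lesssim\|\zeta_2\delta U\|_{H^{11}(\Omega)}\|\zeta_2\delta U\|_{H^{-1}},\qquad \|\delta h\|_{C^3}^2\lesssim\|\delta h\|_{H^{10}}\|\delta h\|_{L^2}.
$$
The two high norms are as small as we wish when $\mathcal N$ is small. Also,
$$
\|\zeta_2\delta U\|_{H^{-1}}\lesssim\|\zeta_1\delta U\|_{H^{-1}}+\|\delta U\|_{C^0(\mathcal C)},\qquad \|\delta h\|_{L^2}\lesssim\|\vartheta\|_{H^1}+\|g\|_{C^0}.
$$

Apply Proposition 4.1 to $(\zeta_1\circ\Psi_{h_1}^{-1})\psi$. The commutators with the cutoff are supported in $\Psi_{h_1}(\mathcal C)$, and $\zeta J\vartheta=0$ near $\mathcal C$. Their $C^1$ norms are therefore $O(\|\delta U\|_{C^2(\mathcal C)}+\|g\|_{C^2})$. Moreover, $\psi\circ\Psi_{h_1}-\delta U$ is $O(\|\delta h\|_{L^2})$ in $L^2$. After absorbing the small term, we obtain
$$
\|\zeta_1\delta U\|_{H^{-1}}+\|\vartheta\|_{H^{3/2}}\lesssim\|\zeta_1\delta U\|_{H^{-2}}+\|\vartheta\|_{H^1}+\|g\|_{C^3}+\|\delta U\|_{C^2(\mathcal C)}. \tag{5.2}
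$$

**Step 2. The subsonic region of an exterior flow.** For exterior configurations we claim that
$$
\|\delta U\|_{C^2(\mathcal C)}\lesssim\mathcal D:=\|\zeta_1\delta U\|_{H^{-2}}+\|g\|_{C^3}+|\delta u_\infty|. \tag{5.3}
$$
Take a smooth $\zeta_0$ which vanishes near $\{M\ge1\}$, with $1-\zeta_0$ supported in the interior of $\{\zeta_1=1\}$.

Pull back both equations in divergence form and subtract them. Near $\operatorname{supp}\zeta_0$ this gives
$$
\operatorname{div}(\bar A\nabla\delta U+F)=0,\qquad (\bar A\nabla\delta U+F)\cdot\nu=0\ \text{ on }\partial\Omega.
$$
For small $\mathcal N$, the matrix $\bar A$ is uniformly positive there and locally bounded in $C^{11}$. The field $F$ has fixed compact support, and $\|F\|_{C^2}\lesssim\|g\|_{C^3}$. The local elliptic estimate for conormal problems, with a negative norm as its lower order term, yields
$$
\|\delta U\|_{H^1(\Omega\cap\operatorname{supp}\nabla\zeta_0)}\lesssim\mathcal D. \tag{5.4}
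$$

Let $V=\delta U-\delta u_\infty\cdot x$. Let $\mathbf j$ be $\bar A\nabla\delta U+F$ minus its constant limit at infinity. By (1.3), $\nabla V\in L^2$, and $\bar A$ differs from its limit by a matrix bounded in $L^2$. On $\operatorname{supp}\zeta_0$ we therefore have
$$
\mathbf j=\bar A\nabla V+F',\qquad \|F'\|_{L^2}\lesssim\mathcal D,\qquad \operatorname{div}\mathbf j=0,
$$
and $|\mathbf j\cdot\nu|\lesssim\mathcal D$ on the wall. By conservation of mass, $\mathbf j$ has zero flux through large spheres.

Test this equation with $\zeta_0^2V$ times a radial cutoff at scale $R$. Since the flux vanishes, we may subtract the mean of $V$ in the term supported on $\{R\le|x|\le2R\}$. By the Poincaré inequality, that term is bounded by $C\|\nabla V\|_{L^2}\|\mathbf j\|_{L^2}$ on this annulus. It therefore tends to zero as $R\to\infty$. Using (5.4), we get
$$
\|\nabla(\zeta_0V)\|_{L^2}^2\lesssim\mathcal D^2+\mathcal D\,\|\zeta_0V\|_{L^2(\partial\Omega)}.
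$$
The function $\zeta_0V$ vanishes on an open subset of the connected set $\Omega$. The Poincaré and trace inequalities thus bound it by $C\mathcal D$ in $H^1$ on bounded sets. Local Schauder estimates now give (5.3).

**Step 3. Removal of the compact terms.** On functions with fixed compact support, the embeddings $H^{-1}\subset H^{-2}$ and $H^{3/2}\subset H^1$ are compact. For each $\eta>0$ there are thus finite rank maps such that
$$
\|\zeta_1\delta U\|_{H^{-2}}\le\eta\|\zeta_1\delta U\|_{H^{-1}}+|\Pi(\zeta_1\delta U)|,\qquad \|\vartheta\|_{H^1}\le\eta\|\vartheta\|_{H^{3/2}}+|\Pi'\vartheta|.
$$
Insert these inequalities in (5.2), after using (5.3) in the exterior case, and take $\eta$ small. ∎

## 6 Proof of Theorem 1.1

**Definition 6.1.** A set $\mathscr S\subset C^\infty(\Sigma)$ is *thin* if there are an infinite dimensional normed space $\Theta$, a linear map $J:\Theta\to C^\infty(\Sigma)$, a bounded map $\pi:\mathscr S\to\mathbb R^n$ for some $n$, and a constant $C$, such that
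$$
\|\vartheta\|\le C\big(|\pi(h_2)-\pi(h_1)|+\|h_2-h_1-J\vartheta\|_{C^3}\big) \tag{6.1}
$$
for all $h_1,h_2\in\mathscr S$ and $\vartheta\in\Theta$. No continuity of $\pi$ is required.

**Lemma 6.1.** *If $\mathscr S$ is thin and $L$ is a finite dimensional subspace, then $\mathscr S+L$ is negligible.*

*Proof.* The sum of $\mathscr S$ and a bounded subset of $L$ is thin: choose a decomposition $h+l$ of each element, and use the map $(\pi(h),l)$. The closure of a thin set is also thin: at each point of the closure, define $\pi$ as a subsequential limit along an approximating sequence. It therefore suffices to show that a closed thin set $\mathscr S$ is negligible.

Fix a subspace $\Theta_0\subset\Theta$ of dimension $n+1$. Since $E$ is dense, there is a linear map $J_0:\Theta_0\to E$ with
$$
C\|J_0\vartheta-J\vartheta\|_{C^3}\le\tfrac12\|\vartheta\|.
$$
For $h\in E$, let $Q_h=\{\vartheta\in\Theta_0:\ h+J_0\vartheta\in\mathscr S\}$. By (6.1), for $\vartheta_1,\vartheta_2\in Q_h$,
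$$
\|\vartheta_2-\vartheta_1\|\le2C\,|\pi(h+J_0\vartheta_2)-\pi(h+J_0\vartheta_1)|.
$$
Thus $Q_h$ is a Lipschitz image of a subset of $\mathbb R^n$, and it has Lebesgue measure zero in $\Theta_0$. The closed set $\mathscr S\cap E$ therefore has empty interior in $E$.

Let $\mu$ be a Gaussian measure on $E$ with full support. Its Cameron–Martin space is dense in $E$, and translations by elements of that space preserve null sets [4]. Choose $J_0$ with values in that space. By Fubini's theorem,
$$
\mu\big((\mathscr S\cap E)-J_0\vartheta\big)=0\quad\text{for almost every }\vartheta\in\Theta_0.
$$
Hence $\mu(\mathscr S\cap E)=0$. ∎

**Lemma 6.2.** *The set $\mathscr Z$ is a countable union of thin sets.*

*Proof.* Fix a rational ball. Consider the triples $(h,a,b)$, with $|a|=1$, for which the plane $\{a\cdot x=b\}$ meets $\Sigma_h$ in that ball and is orthogonal to $\Sigma_h$ along this intersection. These triples form a separable metric space. It suffices to show that each triple has a neighbourhood whose walls form a thin set.

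Take a point of the intersection curve, and a cutoff $\chi$ equal to $1$ near it. Take $t\in C^\infty(\Sigma)$ which vanishes at that point and has nonzero derivative both along the curve and in the direction $a$. Define $J$ by (4.2).

For two nearby triples, the intersection curves can be parametrized by $t\in I$. By the implicit function theorem, they differ by
$$
O(\|\delta h\|_{C^0}+|\delta a|+|\delta b|).
$$
Subtracting the identities $a_i\cdot\nabla(z-h_i)=0$ gives the same bound for $a_1\cdot\nabla\delta h$ on the first curve. Writing $\delta h=J\vartheta+g$, we find
$$
\|\vartheta''\|_{C^0}\lesssim\|\vartheta'\|_{C^0}+\|g\|_{C^1}+|\delta a|+|\delta b|.
$$
For short $I$, the first term on the right is absorbed. This is (6.1), with $\|\vartheta\|=\|\vartheta''\|_{C^0}$ and $\pi=(a,b)$. ∎

*Proof of Theorem 1.1.* By Lemma 2.2, every $h\in\mathscr T\setminus\mathscr Z$ is the wall of a regular exterior configuration. By separability, countably many of the neighbourhoods $\mathcal N$ in Proposition 5.1 cover all regular exterior configurations.

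For each wall occurring in such an $\mathcal N$, select one configuration in $\mathcal N$ with that wall, and set
$$
\pi(h)=\big(\Pi(\zeta_1U),\ u_\infty\big),\qquad \Theta=C_0^\infty(I)\cap\ker\Pi'.
$$
Give $\Theta$ the $H^{3/2}$ norm. The exterior case of Proposition 5.1 is then (6.1), so these walls form a thin set.

Together with Lemma 6.2, this shows that $\mathscr T$ is contained in a countable union of thin sets. Lemma 6.1 completes the proof. ∎

## 7 Proof of Theorem 1.2

By Lemmas 6.1 and 6.2, the set $\mathscr Z$ is meagre. By Lemma 2.2 and separability, it suffices to show that the walls occurring in one neighbourhood $\mathcal N$ of Proposition 5.1 form a nowhere dense set.

Suppose that their closure contains a neighbourhood of some $h_*$. Then there are $m\ge2$ and $\eta>0$ such that the closure contains $h_*+J\vartheta$ for every $\vartheta\in C_0^\infty(I)$ with $\|\vartheta\|_{C^m}\le\eta$. Fix an integer $l>3m+2$.

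For small $\varepsilon>0$, place in $I$ at least $c\varepsilon^{-1/m}$ disjoint translates of a smooth bump of height $\varepsilon$ and width $C\varepsilon^{1/m}$. Here $C$ is so large that every sum of some of these bumps has $C^m$ norm at most $\eta$. These sums form a family $\mathscr F$ with
$$
\log\#\mathscr F\gtrsim\varepsilon^{-1/m}. \tag{7.1}
$$
Distinct members of $\mathscr F$ satisfy
$$
\|\vartheta_2-\vartheta_1\|_{H^{3/2}}\gtrsim\|\vartheta_2-\vartheta_1\|_{C^0}=\varepsilon. \tag{7.2}
$$

For each $\vartheta\in\mathscr F$, choose a configuration in $\mathcal N$ whose wall satisfies
$$
\|h_\vartheta-h_*-J\vartheta\|_{C^{l+2}}\le\varepsilon^2,
$$
and let $U_\vartheta$ be its pulled back potential.

Near $\mathcal C$ we have $\zeta J\vartheta=0$, so the maps $\Psi_{h_\vartheta}$ are uniformly bounded in $C^{l+2}$ there. The flows are also uniformly subsonic there, and bounded in $C^{12}$. Repeated Schauder estimates bound $U_\vartheta$ in $C^l$ on a fixed neighbourhood of $\mathcal C$ in $\overline\Omega$. The bound is independent of $\vartheta$ and $\varepsilon$.

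By the Kolmogorov–Tikhomirov estimate [12], a bounded subset of $C^l$ on a cube in $\mathbb R^3$ can be covered by $\exp(Cr^{-3/(l-2)})$ balls of radius $r$ in $C^2$. We apply this after cutting off and extending the $U_\vartheta$. The vectors $\Pi(\zeta_1U_\vartheta)$ and $\Pi'\vartheta$ range over bounded finite dimensional sets.

Fix a small $c_1>0$. We can then divide $\mathscr F$ into at most $\exp(C\varepsilon^{-3/(l-2)})$ classes, in each of which the three quantities
$$
\Pi(\zeta_1U_\vartheta),\qquad \Pi'\vartheta,\qquad U_\vartheta\in C^2(\mathcal C)
$$
vary by at most $c_1\varepsilon$.

Since $3/(l-2)<1/m$, the bound (7.1) shows that for small $\varepsilon$ some class contains two distinct elements $\vartheta_1$ and $\vartheta_2$. Apply (5.1) to their configurations, with $\vartheta=\vartheta_2-\vartheta_1$. This gives
$$
\|\vartheta_2-\vartheta_1\|_{H^{3/2}}\le C(c_1\varepsilon+\varepsilon^2),
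$$
with $C$ independent of $c_1$ and $\varepsilon$. Choosing first $c_1$ and then $\varepsilon$ small contradicts (7.2). ∎
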